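\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\KK{\mathbb{K}}
\newcommand\MM{\mathbb{M}}
\newcommand\HH{\mathbb{H}}
\newcommand\OO{\mathcal{O}}
\newcommand\QK{\mathcal{QK}}
\newcommand\ee{\mathbf{e}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tp}{top}

\title{Peterson Isomorphism in $K$-theory at Arbitrary Level\\ and the Zeros of $\tau$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

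\begin{abstract}
Ikeda, Iwao, and Maeno identified a quantum $K$-ring of the flag variety $Fl_n$ with the $K$-homology ring of the affine Grassmannian of $SL_n$, away from the zeros of the $\tau$-functions of the relativistic Toda lattice. We extend their isomorphism to all flag varieties $G/P$ and all level structures, the quantum $K$-rings being defined by quasimaps. We then prove that these isomorphisms also describe everything that the localization discards. The spectrum of the equivariant $K$-homology ring of the affine Grassmannian of $G$ is the disjoint union of the spectra of the localized quantum $K$-rings of the varieties $G/P$, where the level on each simple factor of the Levi subgroup runs over $0,-1,\dots,1-h^\vee$. This is the $K$-theoretic form of Peterson's stratification.
\end{abstract}

\section{Introduction}

Let $G$ be a simple and simply connected complex algebraic group, and let $Gr_G$ be its affine Grassmannian. A theorem of Peterson describes the whole spectrum of the homology ring of $Gr_G$. It is the disjoint union, over the standard parabolic subgroups $P$, of the spectra of the rings $QH^*(G/P)$ with their quantum parameters inverted (see \cite{Ri,LS,Ch}). The piece for $P=B$ is open and dense.

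In $K$-theory the open piece was found for $SL_n$ by Ikeda, Iwao, and Maeno \cite{IIM}. By solving the relativistic Toda lattice they obtained an isomorphism
\begin{equation}\label{eq:IIM}
\begin{gathered}
\Phi_n:\QK(Fl_n)[Q_i^{-1}]\overset{\sim}{\longrightarrow}K_*(Gr_{SL_n})[\sigma_i^{-1},\tau_i^{-1}],\\
z_i\mapsto\frac{\tau_i\sigma_{i-1}}{\sigma_i\tau_{i-1}},\qquad
Q_i\mapsto\frac{\tau_{i-1}\tau_{i+1}}{\tau_i^2},
\end{gathered}
\end{equation}
where $\QK(Fl_n)$ is given by the Kirillov--Maeno presentation. Kato \cite{K1,K3} then proved a Peterson isomorphism for the Givental--Lee rings $QK_T(G/P)$ in all types, and Chow and Leung \cite{CL} gave another proof. The map $\Phi_n$ differs from Kato's by an automorphism \cite{IIN}, and its equivariant version is in \cite{IINY}. For Toda presentations of quantum $K$-rings, see \cite{AHMOX,BHIKY,Toda}.

These results do not give a stratification, because Kato's maps reach only points at which every $\sigma_i$ is nonzero. We show that the remaining points belong to quantum $K$-theory with a \emph{level structure}, a twist by determinant line bundles introduced by Ruan and Zhang \cite{RZ}.

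\subsection{$\tau$-functions}
Let $T$ be a maximal torus of $G$ and $W$ the Weyl group. Let $\alpha_i$, $\omega_i$, $\omega_i^\vee$ $(i\in I)$ be the simple roots, the fundamental weights, and the fundamental coweights. We write $\Lambda\subset\tilde\Lambda$ for the coroot and coweight lattices, and $R(\,\cdot\,)$ for representation rings over $\ZZ$.

Let $B$ be the Borel subgroup whose roots are negative. A subset $J\subset I$ determines a parabolic subgroup $P=LU\supset B$. The Levi factor $L$ has root system $\Delta_J$, Weyl group $W_J$, and coroot lattice $\Lambda_J$. We denote the connected components of $J$ by $J_l$, their highest roots by $\theta_l$, and their dual Coxeter numbers by $h_l^\vee$.

Our object of study is
\[
Y=\operatorname{Spec}K_*^G(Gr_G).
\]
Consider the $i$th fundamental spherical Schubert variety in the affine Grassmannian of the adjoint group. Let $\sigma_i$ be the class of its structure sheaf. Let $\tau_i$ be the class of the ideal sheaf of the complement of its open cell, twisted by a character so as to be $G$-equivariant. Formulas are given in \S\ref{ssec:tau}. For $SL_n$ these classes specialize to the functions in \eqref{eq:IIM}, up to the numbering of the nodes \cite{IIN,IINY}.

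The ring $K_*^G(Gr_{G_{\rm ad}})$ is graded by $\tilde\Lambda/\Lambda$, with neutral part $K_*^G(Gr_G)$. Hence powers of $\sigma_i$ and $\tau_i$ are functions on $Y$, and we may define the open set
\[
Y^J=\{\sigma_i\tau_i\neq0\text{ for all }i\notin J\}\subset Y .
\]

\subsection{Quantum $K$-theory with level}
A \emph{level} for $G/P$ is a $W_J$-invariant symmetric form $\kappa:\Lambda\times\Lambda\to\ZZ$ that is even on $\Lambda_J$. We also view $\kappa$ as a map from $\Lambda$ to the weight lattice. Its \emph{type} is
\[
k=(k_l),\qquad k_l=\tfrac12\kappa(\theta_l^\vee,\theta_l^\vee).
\]
Every integer vector $k$ occurs: put $\kappa(\alpha_j^\vee)=k_l|\theta_l|^2|\alpha_j|^{-2}\alpha_j$ for $j\in J_l$, and $\kappa(\alpha_i^\vee,\alpha_{i'}^\vee)=0$ for $i,i'\notin J$.

For $\nu\in\Lambda$ let $\mathcal F_\nu$ be the $L$-bundle on $\PP^1$ induced from the $T$-bundle of degree $\nu$. By the genus zero case of \cite{BH}, the stack of $L$-bundles on $\PP^1$ has a line bundle $\mathcal D_\kappa$, unique up to isomorphism, on whose fiber at each $\mathcal F_\nu$ the torus acts by $e^{-\kappa(\nu)}$. For example, a virtual $L$-module $E$ with weights $\mu$ gives the level $\kappa_E=\sum\mu\otimes\mu$, and
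\[
\mathcal D_{\kappa_E}=\det R\Gamma(\PP^1,E_{\mathcal F}(-1))^{-1}.
\]

A \emph{quasimap} to $G/P$ is an $L$-bundle $\mathcal F$ on $\PP^1$ with a section of the associated bundle with fiber $\overline{G/U}=\operatorname{Spec}\CC[G]^U$, generically lying in $G/U$. The points where it leaves $G/U$ are its \emph{defects}. Quasimaps of degree $d\in\Lambda/\Lambda_J$ form a projective variety $QM_P^d$, in which the maps $\PP^1\to G/P$ are dense \cite{BG}. For $P=B$ this is the quasimap space of \cite{GL,BF1}.

Let $\widetilde{QM}{}^d_P$ be an equivariant resolution of singularities. For $f\in R(L)$ let $f_0$ be the class associated with $f$ and the fiber of $\mathcal F$ at $0\in\PP^1$. Put
\begin{equation}\label{eq:corr}
\la f\ra=\sum_d Q^d\,\chi\bigl(\widetilde{QM}{}^d_P,\ \mathcal D_\kappa\otimes f_0\bigr)\in R(G)[[Q]],
\end{equation}
where $Q=(Q_i)_{i\notin J}$ and $Q^d=\prod_iQ_i^{\la d,\omega_i\ra}$. This does not depend on the resolution. We extend it $R(G)[Q]$-linearly.

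\begin{definition}
The \emph{quantum $K$-ring of level $\kappa$} is
\[
\QK_G^\kappa(G/P)=\bigl(R(G)\otimes R(L)[Q]\bigr)\big/\{a\mid\la ab\ra=0\text{ for all }b\}.
\]
The $T$-equivariant and non-equivariant rings are obtained by base change along $R(G)\to R(T)\to\CC$.
\end{definition}

This ring deforms $K_G(G/P)$ (Proposition \ref{prop:pres}). At level zero it agrees, after localization, with the Givental--Lee ring (\S\ref{ssec:zero}).

\subsection{$K$-theoretic Peterson isomorphism}
Our main results are the following two theorems. Both hold over $\ZZ$, and both survive the base changes just mentioned.

\begin{theorem}\label{thm:iso}
Let $\kappa$ be any level for $G/P$, of type $k$. There are an integral closed subscheme $Y_{J,k}\subset Y^J$ of codimension $|J|$, depending only on $J$ and $k$, and an isomorphism of $R(G)$-algebras
\[
\Phi:\QK_G^\kappa(G/P)[Q_i^{-1}]\overset{\sim}{\longrightarrow}\OO(Y_{J,k}).
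\]
For $i\notin J$ and for $W_J$-invariant $\beta\in\Lambda$ it satisfies
\begin{equation}\label{eq:Phi}
e^{-\omega_i}\mapsto\frac{\tau_i}{\sigma_i},\qquad
Q^\beta\mapsto\prod_{i\notin J}\sigma_i^{-\la\beta,\alpha_i\ra}\Bigl(\frac{\sigma_i}{\tau_i}\Bigr)^{\kappa(\beta,\alpha_i^\vee)}.
\end{equation}
\end{theorem}

The isomorphism \eqref{eq:IIM} is the non-equivariant case of $G=SL_n$, $P=B$, $\kappa=\kappa_{\CC^n}$ (\S\ref{ssec:Fl}). Kato's isomorphism corresponds to $\kappa=0$. Thus the discrepancy between the two maps is a change of level.

\begin{theorem}\label{thm:strata}
We have a decomposition into locally closed subschemes
\[
\operatorname{Spec}K_*^G(Gr_G)=\bigsqcup_{J\subset I}\ \bigsqcup_{-h_l^\vee<k_l\le0}Y_{J,k}.
\]
For fixed $J$, these $\prod_lh_l^\vee$ strata are the connected components of the locus where $\sigma_j\tau_j$ vanishes exactly for $j\in J$. For $j\in J_l$, the function $\sigma_j$ is invertible on $Y_{J,k}$ if $k_l=0$, and is zero otherwise.
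\end{theorem}

\begin{example}
For $SL_3$ the non-equivariant spectrum is the plane with coordinates $h_1,h_2$, and by \cite{IIM}
\[
\tau_1=h_2,\quad\tau_2=h_1^2+h_1-h_2,\quad\sigma_1=1+h_1+h_2,\quad\sigma_2=(1+h_1)^2-h_2.
\]
There are eight strata. The isomorphism \eqref{eq:IIM} describes the complement of the four curves on which these functions vanish. The curves meet only at $(0,0)$, $(-1,0)$, $(-2,1)$, and these points are the strata for $P=G$ with $k=0,-1,-2$. With those points removed, each curve is the spectrum of a localized quantum $K$-ring of $\PP^2$, of type $0$ or $-1$.
\end{example}

\subsection{Method of construction}
We use loop rotation to realize the $K$-homology rings of $Gr_G$ and $Gr_L$ by difference operators. The fixed points of the quasimap spaces give a series of difference operators $\Omega^P$. The geometric step is a factorization of the series for $G/B$ into $\Omega^P$ and the series for $L/(B\cap L)$. It shows that $\Omega^P$ intertwines $R(G)$ with a family of operators coming from $Gr_L$. The algebraic step identifies $Y^J$ with $\operatorname{Spec}K_*^L(Gr_L)$, where each level defines an evident closed subscheme. For Theorem \ref{thm:strata} we attach to a point of $Y$ a module over the affine nil-Hecke algebra, and read the level off an extremal vector.

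Several ingredients have antecedents. Embeddings of the ring for $G$ into the rings for its Levi subgroups were conjectured by Finkelberg and Tsymbaliuk \cite{FT} and constructed by Kato \cite{K4}. Propositions \ref{prop:Psi} and \ref{prop:Levi} are versions of his result, which we prove in the form we need. Operators as in Lemma \ref{lem:shift} were studied in classical types by Di Francesco and Kedem \cite{DFK}. The factorization is modeled on the transitivity of geometric Eisenstein series \cite{BG}. The link between quasimaps and $q$-Whittaker polynomials is due to Braverman and Finkelberg \cite{BF1,BF2}.

\subsection{Further discussions}
At nonzero level our theorems concern the quasimap ring defined above. We do not prove a comparison with the stable map version of \cite{RZ}, which may involve a mirror transformation. We also do not determine the images of Schubert classes at nonzero level. Finite ranges of levels are familiar from the gauge theory of Grassmannians \cite{CK}. In Theorem \ref{thm:strata} the range is dictated by the affine Grassmannian.

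\subsection{Organization}
Section \ref{sec:ops} treats the difference operators, and Section \ref{sec:qm} the quasimap spaces. Theorems \ref{thm:iso} and \ref{thm:strata} are proved in Sections \ref{sec:iso} and \ref{sec:strata}. Section \ref{sec:ex} contains examples and the comparison with earlier results.

\section{Difference Operators and $\tau$-functions}\label{sec:ops}

In this section $J$ is fixed. The word \emph{dominant} and the dominance order refer to $\Delta_J$.

\subsection{The ring $\KK_J$}
Let $R=\ZZ[q^{\pm1/N}]$ with $N$ sufficiently divisible, $\FF=\Frac R$, and $S=R\otimes R(T)$. By ``$q=1$'' we mean $q^{1/N}=1$. For $\lambda\in\tilde\Lambda$ let $t_\lambda$ be the automorphism $e^\mu\mapsto q^{\la\lambda,\mu\ra}e^\mu$ of $S$. We use the rings of difference operators
\[
\mathscr T=\bigoplus_\lambda S\,t_\lambda\ \subset\ \mathscr D=\bigoplus_\lambda\Frac(S)\,t_\lambda\ \subset\ \widehat{\mathscr D}.
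\]
In $\widehat{\mathscr D}$ we allow sums supported on finitely many cones $\lambda-\sum_{i\in I}\ZZ_{\ge0}\alpha_i^\vee$. Put
\[
\Gamma_J=\prod_{\alpha\in\Delta_J^+}\prod_{n\ge0}(1-q^{-n}e^{-\alpha}),\qquad c_\lambda=t_\lambda(\Gamma_J)/\Gamma_J\in\Frac(S).
\]
Let $\vartheta_J$ be the automorphism $ft_\lambda\mapsto fc_\lambda^{-1}t_\lambda$ of $\mathscr D$ and of $\widehat{\mathscr D}$.

The group $\tilde\Lambda\rtimes W_J$ is an extended affine Weyl group. Its simple roots $a$ are the $\alpha_j$ $(j\in J)$ and the $\delta-\theta_l$, where $e^\delta=q$ and $s_{\delta-\theta_l}=t_{-\theta_l^\vee}s_{\theta_l}$. We write $\bar a$ for the finite part of $a$, and $\hat J_l$ for the set of simple roots belonging to $J_l$. The Demazure operators $D_a=(1-e^a)^{-1}(1-e^as_a)$ satisfy $D_a^2=D_a$, the braid relations, and
\begin{equation}\label{eq:Leib}
D_af=s_a(f)D_a+\frac{f-s_a(f)}{1-e^a}\qquad(f\in S).
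\end{equation}
Define $D_x$ by reduced words, with $D_\pi=\pi$ when $\pi$ has length zero. The nil-Hecke algebra is $\HH_J=\bigoplus_xSD_x$. Let $w_J$ be the longest element of $W_J$, and put $\ee=D_{w_J}$.

Define $\OO_\lambda\in\mathscr D$ by $\OO_\lambda\ee=D_{t_\lambda}\ee$. These elements form a $\Frac(S)$-basis of $\mathscr D$, triangular for the Bruhat order. Put
\[
\MM_J=\bigoplus_\lambda S\OO_\lambda\cong\HH_J\ee,\qquad\KK_J=\MM_J^{W_J}\cong\ee\HH_J\ee .
\]
Then $\KK_J$ is a subring of $\mathscr D$, graded by $\tilde\Lambda/\Lambda_J$, and it acts faithfully on $S^{W_J}$. Let $K_J$ be its specialization at $q=1$. A superscript $0$ will denote the part whose degrees lie in $\Lambda/\Lambda_J$. By \cite{KK,LSS} (see also \cite[\S1]{K1}), localization to fixed points gives
\[
K_I=K_*^G(Gr_{G_{\rm ad}}),\qquad K_I^0=K_*^G(Gr_G),
\]
and the $\OO_\lambda$ become the classes of the structure sheaves of Schubert varieties.

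For dominant $\lambda$, and $f\in S$ invariant under the stabilizer $W_{J,\lambda}$, define $M_{\lambda,f}\in\MM_J$ by $M_{\lambda,f}\ee=D_{t_\lambda}\,t_{-\lambda}(f)\,\ee$.

\begin{lemma}\label{lem:M}
The elements $M_{\lambda,f}$ belong to $\KK_J$ and span it. Moreover
\[
M_{\lambda,f}=fc_\lambda t_\lambda+(\text{terms }t_\nu\text{ with }\nu<\lambda).
\]
\end{lemma}
\begin{proof}
Let $w'$ be the longest element of $W_{J,\lambda}$. Since $t_{-\lambda}(f)$ commutes with $D_{w'}$, we may replace $t_\lambda$ by $t_\lambda w'$ in $D_{t_\lambda}$. Every $s_j$ $(j\in J)$ is a left descent of $t_\lambda w'$, so $M_{\lambda,f}$ is invariant.

The element $t_\lambda$ is the shortest in $t_\lambda W_J$. Its inversions are the roots $\alpha+n\delta$ with $\alpha\in\Delta_J^+$ and $0\le n<\la\lambda,\alpha\ra$. This gives the leading term.

Now let $F=\sum f_\nu\OO_\nu\in\KK_J$. Choose a maximal dominant $\lambda$ such that $f_\nu\ne0$ for some $\nu\in W_J\lambda$. The coefficient of $t_\lambda$ in $F$ is $f_\lambda c_\lambda$, so $f_\lambda$ is $W_{J,\lambda}$-invariant. By invariance, $F-M_{\lambda,f_\lambda}$ involves no $t_\nu$, and hence no $\OO_\nu$, with $\nu\in W_J\lambda$. We conclude by induction.
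\end{proof}

\subsection{The action of the $\tau$-functions}\label{ssec:tau}
Put $\sigma^\lambda=\OO_\lambda=M_{\lambda,1}$ for dominant $\lambda$. If $\lambda,\lambda'$ are dominant and $w\in W_J$ is the shortest element of $wW_{J,\lambda}$, then
\begin{equation}\label{eq:mult}
\OO_{w\lambda}\,\sigma^{\lambda'}=\OO_{w(\lambda+\lambda')}.
\end{equation}
Indeed $wt_\lambda$ keeps the inversions of $t_{\lambda'}$ positive, so the lengths add.

For $i\in I$ put $\sigma_i=\sigma^{\omega_i^\vee}$, and define $\tau_i^+\in\KK_J$ by $\tau_i^+\ee=D_{t_{\omega_i^\vee}}e^{\omega_i}\ee$. Put
\[
\tau_j=e^{-\omega_j}\bigl(\OO_{\omega_j^\vee}-\OO_{s_j\omega_j^\vee}\bigr)\quad(j\in J),\qquad
\tau_i=e^{-\omega_i}t_{\omega_i^\vee}\quad(i\notin J).
\]
For $i\notin J$ the elements $\sigma_i=t_{\omega_i^\vee}$ and $\tau_i$ are units. For $J=I$ and $q=1$ we recover the classes of the introduction.

Define a bilinear form on $S$ as a constant term:
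\[
(f,g)=\operatorname{CT}\Bigl(f\cdot(-w_J)(g)\cdot\prod_{b>0}(1-e^{-b})\Bigr),
\]
where $b$ runs over the positive real affine roots of $\Delta_J$. For a dominant weight $\mu$ let $p_\mu$ be the Macdonald polynomial of $L$ with parameters $(q^{-1},0)$. The $p_\mu$ form a basis of $\FF\otimes S^{W_J}$, unitriangular with respect to orbit sums. They are orthogonal for this form and have nonzero norms. Write $\mu_j=\la\alpha_j^\vee,\mu\ra$ and
\[
\hat p_\mu=p_\mu\Big/\prod_{j\in J}\prod_{n=1}^{\mu_j}(1-q^{-n}).
\]
We set $\hat p_\mu=0$ if $\mu$ is not dominant.

\begin{lemma}\label{lem:shift}
The ring $\KK_J$ is closed under the adjoint $F\mapsto F^*$, and we have $\sigma_i^*=\sigma_i$ and $(\tau_i^+)^*=\tau_i$. Moreover
\[
\sigma_i\,p_\mu=q^{\la\omega_i^\vee,\mu\ra}p_\mu,\qquad
\tau_i^+p_\mu=q^{\la\omega_i^\vee,\mu+\omega_i\ra}p_{\mu+\omega_i},\qquad
\tau_i\,\hat p_\mu=q^{\la\omega_i^\vee,\mu\ra}\hat p_{\mu-\omega_i}.
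\]
In particular, for $j\in J$,
\begin{equation}\label{eq:Hirota}
\tau_j^+\tau_j=\sigma_j^2-\prod_{i\ne j}\sigma_i^{-\la\alpha_j^\vee,\alpha_i\ra},
\end{equation}
and $\tau_j\tau_j^+$ is also a nonzero polynomial in the $\sigma_i$.
\end{lemma}
\begin{proof}
We have $(1-e^{-a})D_a(f)=s_a(f)-e^{-a}f$, and $s_a$ permutes the positive roots other than $a$. It follows that $*$ is the composite of $-w_J$ with the anti-automorphism $f\mapsto f$, $D_x\mapsto D_{x^{-1}}$ of $\HH_J$. Hence $\sigma_i^*=\sigma_i$. The assertions for $i\notin J$ are immediate, so let $j\in J$. We have
\[
\ee\,e^{-w_J\omega_j}=e^{-\omega_j}(D_{\alpha_j}-1)D_{s_jw_J},
\]
because both sides are invariant under left multiplication by $W_J$ and have the same coefficient of $w_J$. Applying this to $\OO_{w_J\omega_j^\vee}$ gives $(\tau_j^+)^*=\tau_j$.

Next, expand the coefficients of all operators as series in the $e^{-\alpha}$, $\alpha\in\Delta_J^+$. We have $D_a=(1-e^a)^{-1}+(1-e^{-a})^{-1}s_a$. Induction on the length shows that $D_x$ has constant term $x$ whenever all inversions of $x$ have positive finite part. This applies to $t_{\omega_j^\vee}$ and to $s_jt_{\omega_j^\vee}$. The terms of highest weight in $\sigma_j$, $\tau_j^+$, $\tau_j$ are therefore
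\[
t_{\omega_j^\vee},\qquad t_{\omega_j^\vee}e^{\omega_j},\qquad e^{-\omega_j}\bigl(t_{\omega_j^\vee}-t_{\omega_j^\vee-\alpha_j^\vee}\bigr).
\]
So these operators raise the index of $p_\mu$ by at most $0$, $\omega_j$, $-\omega_j$ respectively. The same bounds for their adjoints show that they raise it by exactly these amounts, and the highest terms give the coefficients. The last assertions follow by faithfulness.
\end{proof}

\subsection{Toda coordinates}
By a \emph{monomial} we mean a product of elements $\sigma_i,\tau_i$ $(i\in I)$. A \emph{polynomial} is a linear combination of monomials.

\begin{proposition}\label{prop:Psi}
There is an injective homomorphism of graded $R$-algebras $\Psi_J:\KK_J\to\mathscr T$ with $\Psi_J(\sigma_i)=t_{\omega_i^\vee}$ and $\Psi_J(\tau_i)=e^{-\omega_i}t_{\omega_i^\vee}$. It has the following properties.

(1) For every $F\in\KK_J$ there is a monomial $m$ such that $Fm$ is a polynomial.

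(2) $\Psi_J(M_{\lambda,f})=ft_\lambda+{}$lower terms. Hence $\Psi_J$ remains injective at $q=1$, and an element of $\FF\otimes\KK_J$ with image in $\mathscr T$ belongs to $\KK_J$.

(3) Let $F\in\KK_J$. If all $\mu_j$ $(j\in J)$ are large, then $F\hat p_\mu$ is obtained from $\Psi_J(F)e^\mu$ by the substitution $e^{\mu'}\mapsto\hat p_{\mu'}$.
\end{proposition}
\begin{proof}
Apply the expansion used above to $F$ and to $F^*$. It shows that $F$ acts as a finite sum $\sum_\xi F_\xi$ with $F_\xi p_\mu\in\FF p_{\mu+\xi}$. Choose a dominant coweight $\lambda$ that separates these $\xi$. A Vandermonde argument with the elements $\sigma^{s\lambda}F\sigma^{(n-s)\lambda}$ gives $F_\xi\sigma^{n\lambda}\in\FF\otimes\KK_J$ for large $n$.

In the expansion of this last operator, $\xi$ is the only maximal weight, as one sees by applying it to a generic $p_\mu$. So $F_\xi p_\mu=g_\xi(q^\mu)p_{\mu+\xi}$ for a Laurent polynomial $g_\xi\in\FF[\tilde\Lambda]$. By Lemma \ref{lem:shift}, right multiplication by a suitable product of the $\sigma_i,\tau_i^+$ turns $F$ into an $\FF$-linear combination of such products. Taking adjoints, every element of $\KK_J$ is a Laurent polynomial over $\FF$ in the $\sigma_i,\tau_i$, inside the skew field of fractions of $\mathscr D$.

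By Lemma \ref{lem:shift}, the $\sigma_i,\tau_i$ satisfy the same $q$-commutation relations as their proposed images. A monomial with proposed image $gt_\lambda$ has leading term $gc_\lambda t_\lambda$, so distinct monomials are linearly independent. This defines $\Psi_J$ over $\FF$ and proves (1) and (3). It also shows that $\Psi_J(F)$ and $\vartheta_J(F)$ have the same maximal terms.

By Lemma \ref{lem:M}, the maximal terms of an element of $\KK_J$ lie in $Sc_\lambda t_\lambda$. Subtracting monomials one at a time, we see that the polynomial $Fm$ has coefficients in $R$. Thus $\Psi_J(\KK_J)\subset\mathscr T$, and (2) follows by triangularity.
\end{proof}

\begin{lemma}\label{lem:sat}
If $F\in\mathscr D$ and $Fm\in\KK_J$ for a monomial $m$, then $F\in\FF\otimes\KK_J$.
\end{lemma}
\begin{proof}
Since $\mathscr D$ is a domain, $F$ is $W_J$-invariant. Multiplying further by elements $\tau_i^+$, we get $Fg\in\MM_J$ with $0\ne g\in R[\sigma_i\mid i\in I]$. By \eqref{eq:mult}, right multiplication by $g$ is an injective $\FF$-linear endomorphism of $\bigoplus_\lambda\FF\OO_\lambda$. Choose a left inverse and extend it $\Frac(S)$-linearly to $\mathscr D$. Applying it to $Fg$ gives $F\in\FF\otimes\MM_J$.
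\end{proof}

\section{Quasimap Spaces}\label{sec:qm}

\subsection{Fixed points}
Let $u$ be the coordinate on $\PP^1$, and let $\CC^*$ act so that the function $u$ has weight $q$. Suppose that $T\times\CC^*$ acts on a variety with finitely many fixed points, and let $\pi$ be an equivariant resolution. The \emph{multiplicity} at a fixed point $y$ is the sum of $\chi(C,1/\lambda_{-1}N_C^*)$ over the fixed components $C$ above $y$.

This is the coefficient of $y$ in the localization of $R\pi_*\OO$, so it does not depend on $\pi$. As quotient singularities are rational, we may also compute it on a proper birational model that is a smooth Deligne--Mumford stack. We choose our resolutions to be functorial for smooth morphisms. They are isomorphisms over the smooth locus, and all algebraic group actions lift to them \cite{Kol}.

A fixed quasimap is generically constant, with value $wP$ for some $w\in W/W_J$. For $w=1$, its $L$-bundle is the modification of the trivial bundle by some $\nu\in\Lambda$ at $0$ and some $\nu'\in\Lambda$ at $\infty$. All $W_J$-conjugates of $\nu$ and $\nu'$ are sums of positive coroots, so each degree has finitely many fixed points $(w,\nu,\nu')$. At $(1,\nu,\nu')$ the line bundle attached to a weight $\mu$ is
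\begin{equation}\label{eq:Lmu}
\mathcal L_\mu=e^\mu\otimes\OO\bigl(\la\nu,\mu\ra[0]+\la\nu',\mu\ra[\infty]\bigr).
\end{equation}
Hence $f_0$ restricts there to $t_{-\nu}(f)$.

Let $Z_P^d\subset QM_P^d$ be the \emph{zastava space} of quasimaps that have no defect at $\infty$ and send $\infty$ to the base point. Its fixed points are the $(1,\nu,0)$. Let $a_\nu^P$ be their multiplicities, and put
\[
\Omega^P=\sum_\nu a_\nu^P\,t_{-\nu}\in\widehat{\mathscr D}.
\]
The term with $d=0$ is $1$. We write $a_\beta=a_\beta^B$ and
\[
\Omega_J=\sum_{\beta\in\Lambda_J}a_\beta\,t_{-\beta}.
\]
Thus $\Omega_I=\Omega^B$, and $\Omega_J$ is the corresponding series for $L/B_L$, where $B_L=B\cap L$.

We recall the local description of zastava spaces \cite[\S2]{BFGM}. Let $U^+$ be the unipotent radical opposite to $U$. The stack $U^+\backslash\overline{G/U}/L$ has an open point. For a smooth curve $C$, let $Z_P(C)$ be the space of maps from $C$ to this stack that generically land in that point. Then $Z_P=Z_P(\mathbb A^1)$. A map is determined by its germs at the points where it leaves the open point. Gluing two maps for which these sets of points are disjoint is an \'etale morphism.

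\begin{lemma}\label{lem:loc}
The multiplicity of $QM_P^d$ at $(w,\nu,\nu')$ is
\[
w\Bigl(a_\nu^P\,\overline{a_{\nu'}^P}\Big/\prod_{\alpha\in\Delta_I^+\setminus\Delta_J}(1-e^{-\alpha})\Bigr),
\]
where the bar replaces $q$ by $q^{-1}$.
\end{lemma}
\begin{proof}
We may take $w=1$. Every $U^+$-bundle on $\PP^1$ is trivial. So the open set of quasimaps that generically land in the open $U^+$-orbit is a $U^+$-torsor over $Z_P(\PP^1)$. Near the point in question, gluing is an equivariant \'etale morphism from $Z_P(\PP^1\setminus\infty)\times Z_P(\PP^1\setminus0)$ to $Z_P(\PP^1)$.
\end{proof}

\subsection{Factorization}

\begin{proposition}\label{prop:fac}
We have $\Omega_I=\vartheta_J(\Omega^P)\,\Omega_J$.
\end{proposition}
\begin{proof}
Fix $\beta\in\Lambda$, with class $d$ modulo $\Lambda_J$. We construct a resolution of $Z_B^\beta$ and compute $a_\beta$ on it. Let $\tilde Z$ be the resolution of $Z_P^d$. Let $\mathscr B$ be the smooth stack of $L$-bundles on $\PP^1$ with a trivialized fiber at $\infty$.

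\emph{The morphism $\tilde Z\to\mathscr B$ is smooth.} The group $L$ acts on $U^+\backslash\overline{G/U}/L$ from the left, so $L[u]$ acts on $Z_P^d$. On $L$-bundles this action is regluing around $\infty$. Its root subgroups act on $\tilde Z$, so $[\mathfrak l,\mathfrak l][u]$ acts on $\tilde Z$ by vector fields. Their Kodaira--Spencer classes are given by the \v Cech map
\[
[\mathfrak l,\mathfrak l][u]\longrightarrow H^1(\PP^1,\operatorname{ad}\mathcal F(-\infty)).
\]
This map is onto, because the center of $\mathfrak l$ contributes $H^1(\OO(-1))=0$. This proves smoothness. The same argument applies to the smooth strata of the boundary of $\tilde Z$, which are invariant. Hence the maps $\PP^1\to G/P$ are dense in every fiber of $\tilde Z\to\mathscr B$.

\emph{A resolution of $Z_B^\beta$.} Let $\mathscr B'\to\mathscr B$ classify the stable sections of $\mathcal F/B_L\to\PP^1$ of degree $\beta$ that have no bubble over $\infty$ and pass there through the base point. By \cite{Ca}, the stack of bundles with a stable section is smooth, the sections without bubbles are dense in it, and it maps properly to the stack of bundles with a generalized $B_L$-reduction. So
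\[
\mathscr S=\tilde Z\times_{\mathscr B}\mathscr B'
\]
is a smooth Deligne--Mumford stack of the expected dimension. The based maps $\PP^1\to G/B$ are dense in it.

A quasimap to $G/P$ and a generalized $B_L$-reduction of its bundle compose to a quasimap to $G/B$. The pairs form a projective variety, and the composite is based exactly when both factors are. We obtain a proper birational morphism $\mathscr S\to Z_B^\beta$.

\emph{Localization.} Over a fixed component of $\tilde Z$ lying above $(1,\nu,0)$, the $L$-bundle is constant and equal to $\mathcal F_\nu$. A fixed stable section of $\mathcal F_\nu/B_L$ consists of the section through the base point and a tree of degree $\beta-\nu\in\Lambda_J$ in the fiber over $0$. The tangent class of $\mathscr S$ along the fixed locus is the sum of three terms:
\begin{itemize}
\item the tangent class of $\tilde Z$;
\item $R\Gamma\bigl(\PP^1,\bigoplus_{\alpha\in\Delta_J^+}\mathcal L_\alpha(-\infty)\bigr)$, from the section;
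\item a term from the tree and its node, which depends only on the fiber over $0$.
\end{itemize}
The first contributes $a_\nu^P$. By \eqref{eq:Lmu}, the second contributes
\[
\prod_{\alpha\in\Delta_J^+}\frac{\prod_{n\le0}(1-q^ne^{-\alpha})}{\prod_{n\le\la\nu,\alpha\ra}(1-q^ne^{-\alpha})}=c_{-\nu}^{-1}.
\]
The third is the same as on the based graph space of $L/B_L$, which resolves $Z_B^{\beta-\nu}$, except that the torus now acts on the fiber through $e^\mu\mapsto q^{-\la\nu,\mu\ra}e^\mu$. It contributes $t_{-\nu}(a_{\beta-\nu})$. Therefore
\[
a_\beta=\sum_{\nu\in\beta+\Lambda_J}a_\nu^P\,c_{-\nu}^{-1}\,t_{-\nu}(a_{\beta-\nu}),
\]
which is the assertion.
\end{proof}

\subsection{The series $\Omega_J$ as an intertwiner}
For $f\in S$ and $\beta\in\Lambda_J$, let $\Theta^\beta(f)$ be the $T\times\CC^*$-equivariant Euler characteristic of $f_0$ on the space of quasimaps of degree $\beta$ to $L/B_L$. We use the following two facts, applied to each simple factor of $L$. These quasimap spaces have rational singularities. And for strictly dominant $\mu$,
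\begin{equation}\label{eq:limit}
\Theta^\beta(e^\mu)\longrightarrow\hat p_\mu\qquad q^{-1}\text{-adically, as }\beta\to\infty .
\end{equation}
They are due to Braverman and Finkelberg \cite{BF1,BF2} in the simply laced case. In general they are due to Kato \cite{K1,K2}, the limit being identified in \cite{KNS}.

\begin{proposition}\label{prop:wave}
We have $\vartheta_J(F)\,\Omega_J=\Omega_J\,\Psi_J(F)$ for all $F\in\KK_J$.
\end{proposition}
\begin{proof}
We first treat $F=\phi\in R(L)$. Write
\[
\Psi_J(\phi)=\sum_\nu X_\nu t_{-\nu},\qquad\phi\,\Omega_J-\Omega_J\Psi_J(\phi)=\sum_{\nu\ge0}E_\nu t_{-\nu}.
\]
Lemma \ref{lem:loc}, for $L/B_L$, gives
\begin{multline}\label{eq:E}
\phi\,\Theta^\beta(e^\mu)-\sum_\nu\Theta^{\beta-\nu}(X_\nu t_{-\nu}e^\mu)\\
=\sum_{w\in W_J}w\Bigl(\frac{e^\mu}{\prod_{\alpha\in\Delta_J^+}(1-e^{-\alpha})}\sum_\nu q^{-\la\nu,\mu\ra}E_\nu\,\overline{a_{\beta-\nu}}\Bigr).
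\end{multline}
If all $\mu_j$ are large, the left side tends to $0$ as $\beta\to\infty$, by \eqref{eq:limit} and Proposition \ref{prop:Psi}(3).

Each $a_\nu$ is a localization sum, so it has degree at most $0$ in $q$. Hence $\deg_qE_\nu$ grows at most linearly in $\nu$. Also, $Z_B^\nu$ is affine, has rational singularities, and is contracted to a point by $\CC^*$. So $a_\nu$ is the character of its coordinate ring, and $\overline{a_\nu}=1+O(q^{-1})$ for $\nu\ge0$.

Suppose that some $E_\nu$ is nonzero. Choose a strictly dominant $\mu_0$ such that $\la\nu,\mu_0\ra$ attains its minimum over these $\nu$ at a single $\nu_0$. For $\mu=n\mu_0$ with $n$ large, the highest power of $q$ in each summand on the right of \eqref{eq:E} comes from $\nu_0$. Its total coefficient is $\sum_ww(g)e^{nw\mu_0}$, where $g\ne0$ depends neither on $n$ nor on $\beta\ge\nu_0$. By the Vandermonde determinant this cannot vanish for all large $n$. This contradiction proves the proposition for $F=\phi$.

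Now consider the commuting elements $y_i=\vartheta_J(\tau_i\sigma_i^{-1})=e^{-\omega_i}+{}$lower terms of $\widehat{\mathscr D}$. We claim that there is a series $\Omega'=1+{}$lower terms, supported in $\Lambda_J$, with $y_i\Omega'=\Omega'e^{-\omega_i}$ for all $i$. Indeed, let $e^{-\omega_i}g_it_{-\nu}$ be the terms of the $y_i$ at a minimal $\nu>0$ that occurs. Commutativity gives
\[
(1-q^{\la\nu,\omega_{i'}\ra})g_i=(1-q^{\la\nu,\omega_i\ra})g_{i'}.
\]
So conjugation by a single element $1+gt_{-\nu}$ removes all these terms, and we continue by induction on the height of $\nu$.

The element $\Omega'^{-1}\vartheta_J(\sigma_i)\Omega'$ has leading term $t_{\omega_i^\vee}$, and it $q$-commutes with every $e^\mu$ as $t_{\omega_i^\vee}$ does. So it equals $t_{\omega_i^\vee}$. By Proposition \ref{prop:Psi}(1), $\Omega'$ has the required property for every $F$.

Finally, let $gt_{-\nu}$ be a maximal term of $\Omega_J-\Omega'$. The case $F=\phi$ gives $t_{-\nu}(\phi)=\phi$ for all $\phi\in R(L)$. This forces $\nu=0$, whereas both series begin with $1$. Hence $\Omega_J=\Omega'$.
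\end{proof}

\section{Proof of Theorem \ref{thm:iso}}\label{sec:iso}

\subsection{The open set $Y^J$}

\begin{proposition}\label{prop:Levi}
The ring $\Psi_J(\KK_J)$ is generated by $\Psi_I(\KK_I)$ and the inverses of $\Psi_I(\sigma_i)$ and $\Psi_I(\tau_i)$ for $i\notin J$. Consequently $\Psi_J^{-1}\Psi_I$ induces isomorphisms
\[
K_I[\sigma_i^{-1},\tau_i^{-1}\ (i\notin J)]\cong K_J,\qquad\OO(Y^J)\cong K_J^0 .
\]
The first matches the elements $\sigma_i,\tau_i$ $(i\in I)$ of its two sides.
\end{proposition}
\begin{proof}
Let $\mathscr A\subset\mathscr T$ be the ring generated by the stated elements. Put $\eta=\sum_{i\notin J}\omega_i$ and give $t_\lambda$ the degree $\la\lambda,\eta\ra$. Write $\tp$ for the part of highest degree. Then $\tp\Omega_I=\Omega_J$.

For $F\in\KK_I$ define $F'\in\mathscr D$ by $\vartheta_J(F')=\tp\vartheta_I(F)$. Proposition \ref{prop:wave} for $I$ gives
\[
\vartheta_J(F')\,\Omega_J=\Omega_J\,\tp\Psi_I(F).
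\]
Choose a monomial $m$ and a polynomial $p$ in $\KK_J$ with $(\tp\Psi_I(F))\Psi_J(m)=\Psi_J(p)$. Proposition \ref{prop:wave} for $J$ then gives $F'm=p$. By Lemma \ref{lem:sat} and Proposition \ref{prop:Psi}(2),
\begin{equation}\label{eq:top}
F'\in\KK_J,\qquad\Psi_J(F')=\tp\Psi_I(F).
\end{equation}

Let $X$ be any homogeneous component of $\Psi_I(F)$. Put $\sigma=\prod_{i\notin J}\sigma_i$ and $\tau=\prod_{i\notin J}\tau_i$ in $\KK_I$. Up to a power of $q$ we have $\Psi_I(\tau)\Psi_I(\sigma)^{-1}=e^{-\eta}$, and conjugation by this element separates the degrees. A Vandermonde argument with the elements $\sigma^{n-s}\tau^sF\sigma^s\tau^{n-s}$, followed by Proposition \ref{prop:Psi}(2), gives
\[
\Psi_I(\sigma)^nX\,\Psi_I(\tau)^n\in\Psi_I(\KK_I)
\]
for large $n$. Hence $X\in\mathscr A$. The displayed element equals its own top part, so also $X\in\Psi_J(\KK_J)$ by \eqref{eq:top}. This proves $\mathscr A\subset\Psi_J(\KK_J)$.

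Conversely, consider $M_{\lambda,f}\in\KK_J$. After multiplying by units $\sigma_i$ $(i\notin J)$, we may assume that $\la\lambda,\alpha_i\ra>0$ for $i\notin J$. Then the pair $(\lambda,f)$ also defines an element $F\in\KK_I$. We have just seen that $\Psi_J(F')\in\mathscr A$, and $M_{\lambda,f}-F'$ has only lower terms. Induction on $\lambda$ and Lemma \ref{lem:M} give $\Psi_J(\KK_J)\subset\mathscr A$.

The maps at $q=1$ are therefore surjective. They are injective by Proposition \ref{prop:Psi}(2).
\end{proof}

\subsection{The subschemes $Y_{J,k}$}
A level $\kappa$ defines an automorphism $\gamma_\kappa$ of $\Frac(S)\rtimes(\Lambda\rtimes W_J)$ that fixes $S$ and $W_J$, by
\[
\gamma_\kappa(t_\lambda)=q^{\kappa(\lambda,\lambda)/2}e^{\kappa(\lambda)}t_\lambda .
\]
Let $\varpi_l$ be a formal weight with $\la a^\vee,\varpi_l\ra=1$ for $a=\delta-\theta_l$, and $\la a^\vee,\varpi_l\ra=0$ for the other simple roots. Invariance of $\kappa$ gives $\kappa(\theta_l^\vee)=k_l\theta_l$, and hence
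\begin{equation}\label{eq:gammaD}
\gamma_\kappa(D_a)=e^{k_l\varpi_l}D_ae^{-k_l\varpi_l}\qquad(a\in\hat J_l).
\end{equation}
This lies in $\HH_J^0$ by \eqref{eq:Leib}. Elements of length zero are multiplied by units of $S$. So $\gamma_\kappa$ is an automorphism of $\HH_J^0$ and of $\KK_J^0$.

Let difference operators act on $\Frac(S)[Q^{\pm1}]$ by
\[
(g\,t_{-\nu})\bullet f=Q^\nu g\,\gamma_\kappa(t_{-\nu})(f)\qquad(\nu\in\Lambda).
\]
Then $\KK_J^0$ preserves $S^{W_J}[Q^{\pm1}]$. At $q=1$ an element $F$ acts as multiplication by $\varepsilon_\kappa(F)$, where
\[
\varepsilon_\kappa:K_J^0\longrightarrow R(L)[Q^{\pm1}]
\]
is the $R(L)$-algebra homomorphism given by the substitution $t_{-\nu}\mapsto Q^\nu e^{-\kappa(\nu)}$. It is surjective, because the elements $\gamma_\kappa^{-1}(\ee\pi\ee)$, with $\pi$ of length zero, map to the Laurent monomials in $Q$.

Suppose that $\kappa$ and $\kappa'$ have the same type. Then $\kappa'-\kappa$ is a map from $\Lambda/\Lambda_J$ to the characters of $L$. So $\varepsilon_\kappa$ and $\varepsilon_{\kappa'}$ differ by an automorphism of the target, and have the same kernel.

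\begin{definition}
$Y_{J,k}\subset Y^J=\operatorname{Spec}K_J^0$ is the closed subscheme defined by $\ker\varepsilon_\kappa$.
\end{definition}

It is isomorphic to $\operatorname{Spec}R(L)[Q^{\pm1}]$, so it is integral of codimension $|J|$.

\subsection{The relations}
For $\phi\in R(G)$ put $H_\phi=\Psi_J^{-1}\Psi_I(\phi)\in\KK_J^0$. Propositions \ref{prop:fac} and \ref{prop:wave} give
\[
\vartheta_J(\phi\,\Omega^P)\,\Omega_J=\phi\,\Omega_I=\Omega_I\Psi_J(H_\phi)=\vartheta_J(\Omega^PH_\phi)\,\Omega_J .
\]
Therefore
\begin{equation}\label{eq:key}
\phi\,\Omega^P=\Omega^PH_\phi .
\end{equation}
In particular $\varepsilon_\kappa(H_\phi)$ lies in $R(L)[Q]$, and it reduces to $\phi$ at $Q=0$.

\begin{proposition}\label{prop:pres}
We have
\[
\QK_G^\kappa(G/P)=\frac{R(G)\otimes R(L)[Q]}{\bigl(\phi\otimes1-1\otimes\varepsilon_\kappa(H_\phi)\mid\phi\in R(G)\bigr)}\cong R(L)[Q].
\]
At $Q=0$ this is the $R(G)$-algebra $R(L)=K_G(G/P)$.
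\end{proposition}
\begin{proof}
The invariant rational quadratic forms are spanned by the orbit sums $\sum_w(w\mu)^2$. So a positive multiple of $\kappa$ equals $\kappa_E$ for a self-dual virtual module $E$. The weights of $\det R\Gamma(E_{\mathcal F}(-\infty))^{-1}$ can be read from \eqref{eq:Lmu}. After passing to a finite cover of $\CC^*$, we may therefore linearize $\mathcal D_\kappa$ so that its weight over $(1,\nu,\nu')$ is
\[
q^{(\kappa(\nu,\nu)-\kappa(\nu',\nu'))/2}\,e^{-\kappa(\nu+\nu')}.
\]
Let $\la f\ra_q$ be the resulting $\CC^*$-equivariant version of \eqref{eq:corr}. By Lemma \ref{lem:loc},
\[
\la f\ra_q=\sum_{w\in W/W_J}w\left(\frac{(\Omega^P\bullet f)\cdot\overline{(\Omega^P\bullet1)}}{\prod_{\alpha\in\Delta_I^+\setminus\Delta_J}(1-e^{-\alpha})}\right).
\]
Hence \eqref{eq:key} gives $\phi\la f\ra_q=\la H_\phi\bullet f\ra_q$. The coefficients on both sides are Laurent polynomials in $q^{1/N}$, so we may put $q=1$. We obtain
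\[
\phi\la f\ra=\la\varepsilon_\kappa(H_\phi)f\ra\qquad\text{for all }f\in R(L).
\]
Thus the stated relations hold, and $\QK_G^\kappa(G/P)$ is a quotient of the domain $R(L)[Q]$.

This quotient contains $R(G)[Q]$, because $\la1\ra$ has constant term $1$. The rings $R(G)[Q]$ and $R(L)[Q]$ have the same transcendence degree, which would drop in a proper quotient of $\mathbb Q\otimes R(L)[Q]$. So there are no further relations.
\end{proof}

Under Proposition \ref{prop:Levi}, the function $\phi\in R(G)$ on $Y^J$ is $H_\phi$. Hence $\varepsilon_\kappa$ is an isomorphism of $R(G)$-algebras from $\OO(Y_{J,k})$ to $\QK_G^\kappa(G/P)[Q_i^{-1}]$. Let $\Phi$ be its inverse. In $K_J$ we have $\tau_i/\sigma_i=e^{-\omega_i}$ for $i\notin J$. For $W_J$-invariant $\beta$ we have $\varepsilon_\kappa(e^{\kappa(\beta)}\sigma^{-\beta})=Q^\beta$. These are the formulas \eqref{eq:Phi}, and Theorem \ref{thm:iso} is proved.\qed

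\section{Proof of Theorem \ref{thm:strata}}\label{sec:strata}

In this section $q=1$. Let $m_a>0$ $(a\in\hat J_l)$ be the comarks, so that $\sum m_a\bar a^\vee=0$ and $\sum m_a=h_l^\vee$.

\subsection{The $\tau$-functions on $Y_{J,k}$}

\begin{lemma}\label{lem:values}
Let $j\in J_l$. If $k_l=0$, then $\sigma_j$ is invertible and $\tau_j=0$ on $Y_{J,k}$. If $-h_l^\vee<k_l<0$, then $\sigma_j=0$ on $Y_{J,k}$.
\end{lemma}
\begin{proof}
Let $\lambda\in\Lambda_{J_l}$ be a positive multiple of the $j$th fundamental coweight of $\Delta_{J_l}$. In $K_J$, the element $\sigma^\lambda$ is a power of $\sigma_j$ times a unit. On $R(L)$, both $\OO_\lambda$ and $\OO_{s_j\lambda}$ act as products of operators $D_a$ with $a\in\hat J_l$.

If $k_l=0$, these operators are fixed by $\gamma_\kappa$ and send $1$ to $1$. So $\varepsilon_\kappa(\OO_\lambda)=\varepsilon_\kappa(\OO_{s_j\lambda})=1$. By \eqref{eq:mult} we have $\tau_j\sigma^{\lambda-\omega_j^\vee}=e^{-\omega_j}(\OO_\lambda-\OO_{s_j\lambda})$, and the first claim follows.

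Now let $0<r<h_l^\vee$, where $r=-k_l$. For a weight $\mu$ and $a\in\hat J_l$, put $n=n_a(\mu)=\la a^\vee,\mu+r\varpi_l\ra$. By \eqref{eq:gammaD},
\[
\gamma_\kappa(D_a)(e^\mu)=\sum_{s=0}^{-n}e^{\mu+s\bar a}\quad(n\le0),\qquad
\gamma_\kappa(D_a)(e^\mu)=-\sum_{s=1-n}^{-1}e^{\mu+s\bar a}\quad(n>0).
\]
Put $\xi=(r/h_l^\vee)\sum_{i\in J_l}\omega_i$, so that $n_a(\xi)=r/h_l^\vee$ for all $a\in\hat J_l$. For every $s\ne0$ occurring above,
\[
|\mu+s\bar a-\xi|^2-|\mu-\xi|^2=s\,|\bar a|^2\,(n+s-r/h_l^\vee)<0 .
\]
Thus $\gamma_\kappa(D_a)$ is triangular with respect to the distance from $\xi$. Its diagonal entry at $\mu$ is zero when $n_a(\mu)>0$.

Since $\sum_am_an_a(\mu)=r>0$, every $\mu$ has such an $a$. A reduced word of $t_\lambda$ involves every $a\in\hat J_l$, because $t_\lambda$ has infinite order. So $\gamma_\kappa(\sigma^\lambda)$ is strictly triangular, and hence locally nilpotent. It acts on the domain $R(L)$ as multiplication by $\varepsilon_\kappa(\sigma^\lambda)$, which must therefore be zero.
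\end{proof}

\subsection{Finding the level of a point}

\begin{proposition}\label{prop:cover}
Let $x$ be a point of $Y^J$ at which $\sigma_j\tau_j=0$ for all $j\in J$. Then $x\in Y_{J,k}$ for some $k$ with $-h_l^\vee<k_l\le0$ for all $l$.
\end{proposition}
\begin{proof}
The ring $K_J$ is integral over $K_J^0$. So we may regard $x$ as a homomorphism from $K_J$ to an algebraically closed field $\Bbbk$. Consider the $\HH_J$-module $V=\MM_J\otimes_{\KK_J}\Bbbk$ and the vector $v=1\otimes1$. Since $\ee$ is idempotent, $\ee V=\Bbbk v\ne0$.

Suppose that $j,j'\in J$ are adjacent and $\sigma_{j'}(x)=0$. Multiplying \eqref{eq:Hirota} by $\sigma_j$ gives $\sigma_j(x)=0$. Hence each component $J_l$ is of one of two kinds:
\begin{itemize}
\item[(a)] $\sigma_j(x)\ne0$ and $\tau_j(x)=0$ for all $j\in J_l$;
\item[(b)] $\sigma_j(x)=0$ for all $j\in J_l$.
\end{itemize}

\emph{For a component of kind (a), we have $D_av=v$ for all $a\in\hat J_l$.} The values $\sigma^\lambda(x)$ define a character of the lattice spanned by the $\omega_i^\vee$ with $i\in J_l\cup(I\setminus J)$. By \eqref{eq:Hirota} this character is trivial on $\Lambda_{J_l}$. Take $\lambda$ in the lattice with all $\la\lambda,\alpha_j\ra$ $(j\in J_l)$ large, and put
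\[
v_w=\sigma^\lambda(x)^{-1}\,\OO_{w\lambda}\otimes1\qquad(w\in W_{J_l}).
\]
By \eqref{eq:mult} this is independent of $\lambda$. We have $v_1=v$, and $v_{s_j}=v$ because $\tau_j(x)=0$. The action of $D_a$ on the basis $\OO_\nu$ gives
\[
D_av_w=v_{s_{\bar a}w}\quad\text{if }w^{-1}\bar a<0,\qquad D_av_w=v_w\quad\text{otherwise}.
\]
Fix $j\in J_l$ and put $\xi_0=\sum_{i\in J_l\setminus\{j\}}\omega_i$. Its stabilizer in $W_{J_l}$ is $\{1,s_j\}$. Consider the set
\[
\Sigma=\{w\xi_0\mid v_w=v_{ws_j}\}.
\]
It contains $\xi_0$. If $\xi\in\Sigma$ and $\la\bar a^\vee,\xi\ra<0$, then applying $D_a$ shows that $s_{\bar a}\xi\in\Sigma$. It follows that $\sum_{\xi\in\Sigma}\la\bar a^\vee,\xi\ra\ge0$, with equality only if $\Sigma$ is stable under $s_{\bar a}$. Since $\sum m_a\bar a^\vee=0$, equality holds for every $a$. So $v_w=v_{ws_j}$ for all $w$ and $j$. All the $v_w$ are therefore equal to $v$, which proves the claim.

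\emph{An extremal vector.} Let $W'$ be the group generated by the $s_a$ from the components of kind (b). Let $j$ lie in such a component. By \eqref{eq:mult}, $\OO_{w\lambda}\in\MM_J\sigma_j$ whenever $\lambda$ is dominant and $\la\lambda,\alpha_j\ra\ge2$. Hence $D_yv=0$ for all but finitely many $y\in W'$.

Choose $y\in W'$ of maximal length with $v'=D_yv\ne0$. Operators from different components commute, so for every simple root $a$ we have
\[
D_av'=(1-\epsilon_a)v',\qquad\epsilon_a\in\{0,1\}.
\]
Each $\hat J_l$ contains a root with $\epsilon_a=0$. In kind (a), any root will do. In kind (b), take a left descent of the corresponding factor of $y$, or any finite simple root if that factor is $1$. Thus the integers
\[
k_l=-\sum_{a\in\hat J_l}m_a\epsilon_a
\]
satisfy $-h_l^\vee<k_l\le0$. Choose a level $\kappa$ of type $k$.

Put $\mu=\sum_{j\in J}\epsilon_{\alpha_j}\omega_j$ and $v''=e^{-\mu}v'$. For $a\in\hat J_l$ we have $\la a^\vee,k_l\varpi_l-\mu\ra=-\epsilon_a$. So \eqref{eq:Leib} and \eqref{eq:gammaD} give
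\[
\gamma_\kappa^{-1}(D_a)\,v''=v''\qquad\text{for every simple root }a.
\]
In particular $v''$ spans $\ee V$.

\emph{Conclusion.} Let $F\in K_J^0$ have degree $0$. Write $\gamma_\kappa(F)\ee=\sum_zf_zD_z\ee$, where each $z$ is a product of simple reflections. Then
\[
Fv''=\Bigl(\sum_zf_z\Bigr)v''=\varepsilon_\kappa(F)\,v''.
\]
So $x$ kills the part of $\ker\varepsilon_\kappa$ of degree $0$. For any degree $d$, choose $F_+$ and $F_-$ of degrees $d$ and $-d$ with $\varepsilon_\kappa(F_+F_-)=1$. Then $F_-(x)\ne0$. If $F\in\ker\varepsilon_\kappa$ has degree $d$, then $x$ kills $FF_-$, and hence kills $F$. The kernel is graded, so $x\in Y_{J,k}$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:strata}. By Lemma \ref{lem:values} and Proposition \ref{prop:cover}, the locus where $\sigma_j\tau_j$ vanishes exactly for $j\in J$ is the union of the $Y_{J,k}$ with $-h_l^\vee<k_l\le0$. Each of them is irreducible and closed in this locus.

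It remains to show that they are disjoint. Let $k\ne k'$ be in this range, say with $k'_l<k_l$, and let $\kappa,\kappa'$ be levels of these types. We have
\[
\varepsilon_\kappa=\varepsilon_0\circ\gamma_\kappa,\qquad\varepsilon_{\kappa'}=\varepsilon_{\kappa'-\kappa}\circ\gamma_\kappa .
\]
So an automorphism of $Y^J$ carries the pair $Y_{J,k},Y_{J,k'}$ to the pair $Y_{J,0},Y_{J,k'-k}$. Since $-h_l^\vee<k'_l-k_l<0$, Lemma \ref{lem:values} shows that $\sigma_j$ $(j\in J_l)$ is invertible on the first and zero on the second.\qed

\section{Examples}\label{sec:ex}

\subsection{The flag variety $Fl_n$}\label{ssec:Fl}
Let $G=SL_n$ and $z_j=e^{\omega_{j-1}-\omega_j}$, with $\omega_0=\omega_n=0$. Put $\phi(\zeta)=\prod_j(\zeta-z_j)\in R(G)[\zeta]$. Write the Pieri rule \cite[VI.(6.24)]{Mac} in the basis $\hat p_\mu$ and put $q=1$. This gives
\begin{equation}\label{eq:Pieri}
\Psi_I(\phi(\zeta))=\sum_C\ \prod_{j\in C}\zeta z_{j+1}t_{-\alpha_j^\vee}\prod_{j\notin C\cup(C+1)}(\zeta-z_j),
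\end{equation}
where $C$ runs over the subsets of $\{1,\dots,n-1\}$ with no two consecutive elements.

Take $P=B$ and $\kappa=\kappa_{\CC^n}$. Then $\varepsilon_\kappa(z_{j+1}t_{-\alpha_j^\vee})=Q_jz_j$. So Proposition \ref{prop:pres} equates the $i$th elementary symmetric character with
\[
\sum_{\#A=i}\ \prod_{j\in A}z_j\prod_{j\in A,\ j+1\notin A}(1-Q_j)\qquad(A\subset\{1,\dots,n\},\ Q_n=0).
\]
These are the Hamiltonians $F_i(z,Q)$ of the relativistic Toda lattice, which define $\QK(Fl_n)$ in \cite{IIM}. The formulas \eqref{eq:Phi} become $z_1\cdots z_i\mapsto\tau_i/\sigma_i$ and $Q_i\mapsto\tau_{i-1}\tau_{i+1}/\tau_i^2$. This recovers \eqref{eq:IIM}.

\subsection{Grassmannians}
Keep $G=SL_n$ and let $J=I\setminus\{m\}$. Let $E_1$ and $E_2$ be the $L$-modules with characters $\sum_{j\le m}z_j$ and $\sum_{j>m}z_j$. Put $A_1(\zeta)=\prod_{j\le m}(\zeta-z_j)$ and $A_2(\zeta)=\prod_{j>m}(\zeta-z_j)$, and take $\kappa=k_1\kappa_{E_1}+k_2\kappa_{E_2}$.

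The coweight $-\alpha_m^\vee$ is minuscule for $L$. So $H_{\phi(\zeta)}-A_1A_2$ is determined by its leading term, which is the term $C=\{m\}$ of \eqref{eq:Pieri}. Its image under $\varepsilon_\kappa$ is
\[
-QA_2(0)\,\zeta\ \sum_{i\le m}z_i^{m-1+k_1}\prod_{\substack{j\le m\\j\ne i}}\frac{\zeta-z_j}{z_i-z_j}\ \cdot\ \sum_{i>m}z_i^{-k_2}\prod_{\substack{j>m\\j\ne i}}\frac{\zeta-z_j}{z_i-z_j}.
\]
The range of Theorem \ref{thm:strata} is $-m<k_1\le0$ and $m-n<k_2\le0$. In this range both Lagrange interpolation sums are powers of $\zeta$, and the relations become
\[
A_1(\zeta)A_2(\zeta)-Q\,A_2(0)\,\zeta^{m+k_1-k_2}=\phi(\zeta).
\]
Here the right side has coefficients in the ring $R(G)$ of equivariant parameters. Thus the Grassmannian of $m$-planes contributes $m(n-m)$ strata.

\subsection{Level zero}\label{ssec:zero}
Consider the polynomial form of the Givental--Lee ring $QK_T(G/P)$, with the $Q_i$ inverted. By \cite{K1,K3} it is a quotient of $K_*^T(Gr_G)[\sigma_i^{-1}\ (i\in I)]$. The quotient map commutes with the finite Demazure operators. It sends $\tau_j/\sigma_j$ to $0$ for $j\in J$, and $\tau_i/\sigma_i$ to $[\OO(-\omega_i)]$ for $i\notin J$. The ring is reduced, because its polynomial form is free over $R(T)[Q]$ with a generically semisimple fiber at $Q=0$.

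Invert the classes $[\OO(-\omega_i)]$. By Theorem \ref{thm:strata}, the spectrum of the resulting ring is the base change of a reduced closed subscheme of $Y_{J,0}$. This subscheme has full dimension, so it is all of $Y_{J,0}$. Hence, with complex coefficients, the Givental--Lee rings give exactly the strata with $k=0$. All the other strata lie outside the image of Kato's maps.

\end{document}
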